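\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{latexsym,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title{K\"ahler groups that coarsely embed in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an infinite K\"ahler group which coarsely embeds in a three-manifold group, in a three-dimensional Poincar\'e duality group, or in a uniformly contractible three-manifold of bounded geometry is virtually the fundamental group of a closed orientable surface. We also show that no infinite group with property (T) admits such an embedding. The proofs use neither geometrization nor residual finiteness.
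\end{abstract}

\maketitle

\section{Introduction}

Dimca and Suciu~\cite{DS} showed that an infinite K\"ahler group is never the fundamental group of a closed three-manifold; see~\cite{AIF,BMS} for other proofs. Following work of Friedl and Suciu~\cite{FS}, Kotschick~\cite{Ko} treated arbitrary three-manifolds, where surface groups appear as well. In the case of vanishing first Betti number, the arguments of~\cite{DS,AIF,Ko} rely on geometrization. Accordingly, less is known about Poincar\'e duality groups of dimension three over $\Z$, or $PD_3$-groups. Such a group is not K\"ahler if its virtual first Betti number is positive~\cite{AIF}. Recently Rudd~\cite{Rudd}, building on work of Bader and Sauer~\cite{BS}, proved that a residually finite $PD_3$-group does not have property (T), and deduced that it is not K\"ahler.

We show here that these are phenomena of large-scale geometry, for which no homomorphism between the groups is needed. Recall that a map $f$ of metric spaces is a \emph{coarse embedding} if, for all sequences of pairs of points, $d(x_n,x_n')\to\infty$ is equivalent to $d(f(x_n),f(x_n'))\to\infty$. Countable groups are given proper left-invariant metrics. Inclusions of subgroups and quasi-isometric embeddings are then coarse embeddings.

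\begin{thm}\label{t:main1}
Let $Y$ be one of the following:
\begin{itemize}
\item[(a)] the fundamental group of an arbitrary three-manifold,
\item[(b)] a $PD_3$-group, or the fundamental group of a three-dimensional Poincar\'e complex,
\item[(c)] a uniformly contractible triangulated three-manifold without boundary, with a bounded number of simplices at each vertex.
\end{itemize}
If an infinite K\"ahler group coarsely embeds in $Y$, then it has a subgroup of finite index which is the fundamental group of a closed orientable surface.
\end{thm}

In (c) the metric is the one in which all simplices are regular with unit edges. The setting of~\cite{DS,Ko} is that of an isomorphism in case (a). Coarse embeddings are much more flexible. For example, the Baumslag--Solitar group $BS(1,2)$ is not a three-manifold group, but it coarsely embeds in hyperbolic three-space~\cite{BKK}. The passage to a subgroup of finite index is unnecessary for torsion-free groups, but cannot be avoided in general, see~\ref{ss:torsion}.

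\begin{cor}\label{c:PD}
Every non-trivial K\"ahler subgroup of a $PD_3$-group is the fundamental group of a closed orientable surface. No K\"ahler group is isomorphic, or even quasi-isometric, to a $PD_3$-group.
\end{cor}

On the way we obtain the following extension of the theorems of Fujiwara~\cite{Fu} on three-manifold groups and of Rudd~\cite{Rudd} on residually finite $PD_3$-groups.

\begin{thm}\label{t:T}
No infinite group with property {\rm (T)} coarsely embeds in a space $Y$ as in Theorem~\ref{t:main1}.
\end{thm}

Two other lines of work bear on special cases. Kapovich and Kleiner~\cite{KK} described the two-dimensional groups of type $FP_2$ that act freely on coarse $PD(3)$ spaces, by means of an invariant peripheral structure. A coarse embedding provides no such action. Further, coboundary expansion of the kind used by Rudd forces hyperbolicity~\cite{KN}, so the recently announced proof of Cannon's conjecture~\cite{OAI} suggests another way to exclude property (T) for the $PD_3$-groups themselves. Neither of these results is used here.

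The central step of our proof is Proposition~\ref{p:zero}. It says that for every infinite finitely generated group coarsely embedded in a $PD_3$-group, or in a manifold as in (c), zero lies in the spectrum of the Laplacian on square-summable $1$-cochains. Its proof is elementary, and it takes the place of geometrization. For a K\"ahler group it leads to a fibration over a curve, after which we follow the outline of~\cite{Ko}, with a van Kampen obstruction in place of the theorem of Hempel and Jaco~\cite{HJ} used there. From three-manifold topology we need only the compact core theorem, the prime decomposition and the sphere theorem.

\section{The proof}

We first reduce all three cases to a single class of metric spaces, which we call duality spaces. We then study the groups that coarsely embed in these, and conclude with Theorem~\ref{t:main2}. Throughout, $G$ denotes an infinite finitely generated group.

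\subsection{Removing free products}\label{ss:free}

Infinite K\"ahler groups have one end~\cite{G,ABR}. Infinite groups with property (T) are finitely generated and have one end, by Stallings' theorem and the fixed point property for actions on trees~\cite{BHV}. So in Theorems~\ref{t:main1} and~\ref{t:T} the following standard lemma applies.

\begin{lem}\label{l:free}
If $G$ has one end and coarsely embeds in a free product $\Gamma=\Gamma_1*\Gamma_2$ of finitely generated groups, then it coarsely embeds in one of the factors.
\end{lem}
\begin{proof}
Let $f$ be the embedding, and generate $\Gamma$ by elements of the factors. The elements $x\in\Gamma$ are the edges of the Bass--Serre tree, so each $x$ divides $\Gamma\setminus\{x\}$ into two sides, and any path in the Cayley graph from one side to the other passes through $x$. Hence the edges of the Cayley graph of $G$ whose endpoints are not mapped to the same side lie in the preimage of a ball of fixed radius about $x$. This preimage has uniformly bounded diameter. As $G$ has one end, there is a constant $D$, independent of $x$, such that all points of $f(G)$ at distance more than $D$ from $x$ lie on one side. Orient the edge $x$ towards that side.

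There is no infinite oriented ray in the tree, since all but finitely many of its edges would be within distance $D$ of $f(1)$. So there is a vertex with all its edges pointing inwards. This vertex is a coset of a factor, and $f(G)$ lies in its $D$-neighbourhood.
\end{proof}

The image of $G$ under a coarse embedding in a countable group lies in a coset of a finitely generated subgroup. A finitely generated three-manifold group is the fundamental group of a compact three-manifold~\cite{Scott}, and so, by doubling, a subgroup of the fundamental group of a closed one. This reduces case (a) to case (b).

In case (b) we may assume orientability, since a group is coarsely equivalent to its subgroups of finite index. The fundamental group of an orientable three-dimensional Poincar\'e complex is a free product of $PD_3$-groups and finitely generated virtually free groups, by a theorem of Crisp~\cite{Crisp}. For manifolds this follows from the prime decomposition and the sphere theorem. The virtually free factors coarsely embed in the product of $\Z$ with a surface group of genus two. By Lemma~\ref{l:free} we may therefore assume that $Y$ is an orientable $PD_3$-group, or is as in (c).

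\subsection{Duality spaces}\label{ss:duality}

Let $Y$ be a metric space in which the cardinality of a ball is bounded in terms of its radius. A \emph{$k$-simplex} is an ordered $(k+1)$-tuple of points of $Y$. A \emph{chain} is a possibly infinite linear combination of simplices of uniformly bounded diameter. It is \emph{bounded} if its coefficients are. A \emph{cochain} is an arbitrary function on simplices. It is \emph{coarse} if, for every $r$, it is non-zero on only finitely many simplices of diameter at most $r$. The operators $\partial$ and $\delta$ and the cup and cap products are given by the usual formulae. A coarse cochain $c$ can be evaluated on any chain, and $\langle\delta c,z\rangle=\langle c,\partial z\rangle$. Chains can be pushed forward by coarse embeddings.

We call $Y$ a \emph{duality space} if there are a bounded integral $3$-cycle $\mu$ and an assignment $Q$ of an integral $(3-k)$-cochain to each $k$-simplex, zero for $k>3$, with the following properties:
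\begin{itemize}
\item[(D1)] $\delta Q=Q\partial$; in particular $\delta Q(y)=0$ for $y\in Y$.
\item[(D2)] For every $r$ there is an $R$ such that, for simplices $\sigma,\tau$ of diameter at most $r$, we have $|Q(\sigma)(\tau)|\le R$, and $Q(\sigma)(\tau)=0$ if $d(\sigma,\tau)>R$.
\item[(D3)] $\langle Q(y),\mu\rangle=1$ for all $y\in Y$.
\end{itemize}
One should think of $Q(\sigma)(\tau)$ as an intersection number. By (D2), $Q$ extends to all chains with coefficients in $\Z$, $\R$ or $\Z/2$, and (D1) continues to hold. The definition is a variant of that of a coarse $PD(3)$ space in~\cite{KK}.

\begin{lem}\label{l:examples}
Orientable $PD_3$-groups, and the vertex sets of the manifolds in {\rm (c)}, are duality spaces.
\end{lem}
\begin{proof}
In a finitely generated group $\Gamma$ there are finitely many orbits of $k$-simplices of diameter at most $r$. Hence taking the coefficient of the identity identifies the equivariant cochains with values in $\Z\Gamma$ with the coarse integral cochains. If $\Gamma$ is an orientable $PD_3$-group, then the cohomology of this complex is $\Z$ in degree $3$, with trivial action by translations, and zero in all other degrees. Let $\mu$ be an invariant cycle representing the fundamental class. By Poincar\'e duality there is a coarse $3$-cocycle $Q(1)$ with $\langle Q(1),\mu\rangle=1$. Now define $Q$ equivariantly, by induction on dimension. For one simplex $\sigma$ in each orbit, $Q(\partial\sigma)$ is a coarse cocycle with trivial class, and we choose a coarse primitive $Q(\sigma)$. If $\dim\sigma=4$, then $Q(\partial\sigma)$ is a coarse $0$-cocycle and so is zero. Property (D2) follows from the finiteness of the number of orbits.

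Let $M$ be as in (c), with vertex set $Y$ and dual cell decomposition $M^*$. Uniform contractibility gives, by induction on dimension, augmentation-preserving chain maps $a$ and $a'$ from the finite chains on $Y$ to the cellular chains of $M$ and of $M^*$, which move a simplex by a distance bounded in terms of its diameter. Their coefficients can be bounded in the same way, because for a given diameter only finitely many combinatorial types of filling problem occur. Let $Q(\sigma)(\tau)$ be the intersection number of $a(\sigma)$ and $a'(\tau)$, with signs depending on $\dim\sigma$ chosen so that (D1) holds. Then (D2) is clear. Let $\mu$ be the fundamental cycle of $M$, written using an ordering of the vertices. On the simplices of $M$, the map $a'$ is chain homotopic, with bounded displacement, to the barycentric subdivision map. So $a'(\mu)$ is the fundamental cycle of $M^*$, which gives (D3).
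\end{proof}

From now on $Y$ is a duality space. Given a coarse embedding $f$ into $Y$, we choose a map $p$ in the opposite direction such that $f(p(y))$ is a point of the image closest to $y$. Then $d(p(y),x)$ is bounded in terms of $d(y,f(x))$.

\begin{lem}\label{l:dim}
If $G$ coarsely embeds in a duality space, then every bounded real $4$-cycle on $G$ is the boundary of a bounded chain.
\end{lem}
\begin{proof}
Let $P$ be the cap product with $\mu$, with signs chosen so that $\partial P=P\delta$ and so that the coefficients of $PQ(y)$ add up to $1$. Then $T=p_*PQf_*$ is an augmentation-preserving chain map on the finite chains of $G$, and it vanishes in degree $4$. Define $H\sigma$ inductively as the cone on $\sigma-T\sigma-H\partial\sigma$ from the first vertex of $\sigma$. Then $\partial H+H\partial=1-T$. By (D2) and induction, the $\ell^1$-norms of $T\sigma$ and $H\sigma$, and the distances of their vertices from $\sigma$, are bounded in terms of the diameter of $\sigma$. So $T$ and $H$ extend to bounded chains, and a bounded $4$-cycle $\zeta$ equals $\partial H\zeta$.
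\end{proof}

\subsection{Zero in the spectrum}\label{ss:zero}

The idea of the next proof is that a spectral gap would make a geodesic line the boundary of a real chain that decays in the transverse directions. In dimension three this chain is dual to a $1$-cochain, which can be rounded to an integral one. But an integral cochain that decays is eventually zero, and this turns out to contradict (D3). A passage from real to integral $1$-cochains, for $\ell^1$-norms on finite coverings, is also the key to~\cite{BS,Rudd}.

\begin{prop}\label{p:zero}
Let $Z$ be a connected regular covering of a finite simplicial complex, with infinite deck group $G$. If $G$ coarsely embeds in a duality space, then the Laplacian $\Delta_1=\partial\delta+\delta\partial$ on the square-summable simplicial $1$-cochains of $Z$ is not invertible.
\end{prop}
\begin{proof}
The vertex set of $Z$, with the edge-path metric, is quasi-isometric to $G$, so it has a coarse embedding $f$ in a duality space $Y$. We order the vertices, so that $f_*$ is defined on simplicial chains, and we identify simplicial chains and cochains on $Z$. Suppose that $\Delta_1$ is invertible. Since $Z$ is infinite and connected, $\delta$ is injective on square-summable functions. Its polar decomposition then shows that $\Delta_0=\partial\delta$ is unitarily equivalent to the restriction of $\Delta_1$ to the closure of the image of $\delta$. So $\Delta_0$ is invertible too.

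\smallskip\noindent
\emph{Step 1: weights.}
By cocompactness, $Z$ contains a bi-infinite geodesic edge path $(z_n)_{n\in\Z}$. Let $\gamma$ be the corresponding $1$-cycle and $\gamma^+$ its positive half, so that $\partial\gamma^+=-z_0$. The function $h(z)=\inf_n\,(n+d(z,z_n))$ is $1$-Lipschitz, and $h(z_n)=n$. We evaluate $h$ on a simplex at its first vertex.

Let $\HH^k$ be the Hilbert space of real $k$-cochains $c$ on $Z$ for which $e^{-\varepsilon|h|}c$ is square-summable. The operators $\partial$ and $\delta$ are bounded on these spaces. The matrix of $\Delta_k$ has a bounded number of bounded entries in each row and column, and conjugation by $e^{-\varepsilon|h|}$ changes them by $O(\varepsilon)$. So we can fix $\varepsilon>0$ such that $\Delta_0$ and $\Delta_1$ are invertible on $\HH^0$ and $\HH^1$. (This is the device of Combes and Thomas~\cite{CT}.) There are two consequences.
\begin{itemize}
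\item[(i)] We have $\gamma=\partial w$ for some $w\in\HH^2$. Indeed, $\gamma\in\HH^1$, and $\beta=\Delta_1^{-1}\gamma$ satisfies $\Delta_0\partial\beta=\partial\gamma=0$. So $\partial\beta=0$ and $\gamma=\partial\delta\beta$.
\item[(ii)] Every cocycle $c\in\HH^1$ lies in $\delta\HH^0$. Indeed, $\Delta_1(\delta\Delta_0^{-1}\partial c)=\delta\partial c=\Delta_1c$.
\end{itemize}
Note that the elements of $\HH^k$ tend to zero at infinity on each of the sets $\{|h|\le r\}$. By a \emph{slab} we mean a neighbourhood of finite radius in $Y$ of one of the sets $f(\{|h|\le r\})$.

\smallskip\noindent
\emph{Step 2: a circle-valued function.}
Consider the real $1$-cochain $A=Qf_*w$ on $Y$. By (D2), for each $r$ its restriction to the $1$-simplices of diameter at most $r$ is supported within bounded distance of the image of $f$, and tends to zero at infinity in every slab. Moreover $f^*A\in\HH^1$, because the matrix of $f^*Qf_*$ has bounded entries and is supported within bounded distance of the diagonal.

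The cochain $\delta A=Qf_*\gamma$ is integral. Fix $y_0\in Y$, and define $\theta\colon Y\to\R/\Z$ by $\theta(y)=A(y_0,y)$ modulo $\Z$. Evaluating $\delta A$ on $(y_0,y,y')$ gives
\begin{equation}\label{eq:theta}
A(y,y')\equiv\theta(y')-\theta(y)\pmod{\Z}\qquad\text{for all }y,y'\in Y .
\end{equation}
The function $u=\exp(2\pi i\,\theta\circ f)$ satisfies $|\delta u|\le 2\pi|f^*A|$. By (ii), its real and imaginary parts differ from elements of $\HH^0$ by constants. So $u$ tends to one and the same constant at infinity on all the sets $\{|h|\le r\}$. If one of these sets is infinite, then the constant has modulus one, and we add a constant to $\theta$ to make it equal to $1$. Thus $\theta\circ f$ tends to zero at infinity on each $\{|h|\le r\}$, a statement which is vacuous if all these sets are finite. Applying~\eqref{eq:theta} to pairs $(f(z),y)$ of bounded diameter, we see that $\theta$ tends to zero at infinity in every slab.

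\smallskip\noindent
\emph{Step 3: rounding.}
Lift $\theta$ to $\psi\colon Y\to(-\frac12,\frac12]$, and put $E=A-\delta\psi$. This cochain is integral by~\eqref{eq:theta}, and $\delta E=Qf_*\gamma$. Consider its restriction to the $1$-simplices of diameter at most $r$. If $A(y,y')=0$, then $\psi(y)=\psi(y')$ and $E(y,y')=0$. So the restriction is supported within bounded distance of the image of $f$. It tends to zero at infinity in every slab and is integral, so its support contains only finitely many simplices in any slab.

Let $\chi$ be the characteristic function of $\{y\in Y: h(p(y))>0\}$, and set
$$
c=\delta(\chi\cup E)-Qf_*\gamma^+=\delta\chi\cup E+\bigl(\chi\cup Qf_*\gamma-Qf_*\gamma^+\bigr) .
$$
We claim that $c$ is coarse. The simplices of diameter at most $r$ on which $\delta\chi\cup E$ is non-zero lie within bounded distance of the image of $f$, and $\chi$ is not constant on them. So they all lie in one slab, and there are finitely many of them. The simplices of diameter at most $r$ on which the term in brackets is non-zero lie within bounded distance of points $f(z_n)$. If $n$ is large and positive, then $\chi=1$ and $Qf_*\gamma=Qf_*\gamma^+$ on such a simplex. If $n$ is large and negative, then $\chi=0$ and $Qf_*\gamma^+=0$ on it. So again there are only finitely many, proving the claim.

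Finally, $\delta c=-Qf_*\partial\gamma^+=Q(f(z_0))$. By (D3),
$$
1=\langle\delta c,\mu\rangle=\langle c,\partial\mu\rangle=0 ,
$$
which is a contradiction.
\end{proof}

Let $V$ be the Hilbert space ultrapower of the complex regular representation $\ell^2(G)$ along a non-principal ultrafilter on the natural numbers. Proposition~\ref{p:zero} provides square-summable $1$-cochains $a_j$ on $Z$, of norm one, with $\|\delta a_j\|\to0$ and $\|\partial a_j\|\to0$. These are cochains on the finite complex $Z/G$ with coefficients in $\ell^2(G)$. They define a cocycle with coefficients in $V$ which has norm one and is orthogonal to all coboundaries. Thus the reduced cohomology satisfies
\begin{equation}\label{eq:H1}
\overline{H}{}^1(Z/G;V)\ne0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:T}]
By~\ref{ss:free} and Lemma~\ref{l:examples}, a counterexample $G$ would coarsely embed in a duality space. By a theorem of Shalom~\cite{Sh}, $G$ is a quotient of a finitely presented group $\widehat G$ with property (T). Let $Z$ be the corresponding covering of a finite complex with fundamental group $\widehat G$. Then~\eqref{eq:H1} gives $H^1(\widehat G;V)\neq0$. But the first cohomology of a group with property (T) vanishes for all unitary representations~\cite{BHV}.
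\end{proof}

\subsection{A holomorphic map of rank one}\label{ss:rank}

In this subsection and the next, $G$ coarsely embeds in a duality space and is the fundamental group of a closed K\"ahler manifold $X$, with K\"ahler form $\kappa$. Taking the product with a projective line, we may assume that $n=\dim_\C X\ge2$.

We use Hodge theory for flat Hilbert bundles~\cite{KS,Mok,Rez}: a non-zero reduced cohomology class of degree one is represented by a harmonic form, and on a closed K\"ahler manifold the components of types $(1,0)$ and $(0,1)$ of this form are closed. Apply~\eqref{eq:H1} to the universal covering $\widetilde X$. Since $V$ has an invariant complex conjugation, we obtain a non-zero closed $(1,0)$-form with coefficients in $V$. Its primitive is a non-constant holomorphic map
$$
F\colon\widetilde X\longrightarrow V ,
$$
which is equivariant for an affine isometric action of $G$ whose linear part is the given representation.

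\begin{lem}\label{l:rank}
Both $F$ and the Albanese map of $X$ have complex rank at most one everywhere.
\end{lem}
\begin{proof}
Let $F_k$ be the components of $F$ in an orthonormal basis. The form $\omega=i\sum_k dF_k\wedge d\overline{F}_k$ descends to $X$. Fix $x_0\in\widetilde X$. Then $B(g,g')=F(g'x_0)-F(gx_0)$ is an equivariant $1$-cocycle on $G$ with values in $V$. As in~\cite{Rez}, the class of $\omega$ is a non-zero multiple of the pullback of the class in $H^2(G;\R)$ of
$$
\Omega(g_0,g_1,g_2)=\IM\langle B(g_0,g_1),B(g_1,g_2)\rangle .
$$
Indeed, $\omega$ is the pullback of a constant form on $V$, and $F$ is equivariantly homotopic to a map that is affine on the simplices of a triangulation and sends the vertices into $F(Gx_0)$.

We claim that every closed real $2$-form $\eta$ on $X$ whose class comes from $H^2(G;\R)$ satisfies
\begin{equation}\label{eq:int}
\int_X\omega\wedge\eta\wedge\kappa^{n-2}=0 .
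\end{equation}
Let $e$ be an invariant $2$-cocycle on $G$ that gives the class of $\eta$. Let $\zeta$ be an invariant $4$-cycle on $G$ representing the image in $H_4(G;\R)$ of the Poincar\'e dual of $\kappa^{n-2}$. We have to show that $[\Omega\cup e]$ vanishes on $[\zeta]$. By Lemma~\ref{l:dim}, $\zeta=\partial\xi$ for a bounded chain $\xi$, which need not be invariant.

Represent $B$ by a sequence of equivariant $1$-cochains $B_j$ with values in $\ell^2(G)$. Using the pointwise product of functions on $G$, put
$$
C_j(g_0,\dots,g_4)=\IM\bigl(B_j(g_0,g_1)\,\overline{B_j(g_1,g_2)}\bigr)\,e(g_2,g_3,g_4)\in\ell^1(G) .
$$
On each simplex, $B_j$ is bounded in $j$ and $\delta B_j$ tends to zero in $\ell^2(G)$, all limits being taken along the ultrafilter. By the Leibniz rule and the Cauchy--Schwarz inequality, $\delta C_j$ tends to zero in $\ell^1(G)$ on each simplex. Let $c_j(\sigma)$ be the value of $C_j(\sigma)$ at $1\in G$. By equivariance, the values of $c_j$ on the orbit of $\sigma$ are the values of the function $C_j(\sigma)$. Hence, on the simplices of diameter at most $r$, the cochain $c_j$ is absolutely summable and the $\ell^1$-norm of $\delta c_j$ tends to zero. Therefore
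$$
\langle[\Omega\cup e],[\zeta]\rangle=\lim\,\langle c_j,\zeta\rangle=\lim\,\langle\delta c_j,\xi\rangle=0 ,
$$
which proves~\eqref{eq:int}.

For $\eta=\omega$, the integrand in~\eqref{eq:int} is a positive multiple of $\sum_{k,l}|dF_k\wedge dF_l|^2\,\kappa^n$. So $F$ has rank at most one. If $\alpha$ is a holomorphic $1$-form on $X$, then we may take $\eta=i\alpha\wedge\overline\alpha$, since all classes of degree one come from $G$. This gives $dF_k\wedge\alpha=0$ for all $k$. As $dF\ne0$ on a dense set, any two holomorphic $1$-forms on $X$ have zero wedge product.
\end{proof}

\subsection{The virtual first Betti number}\label{ss:b1}

The factorization in the next proof follows the pattern of Delzant and Py~\cite{DP}. The use of free subgroups with generators near the identity goes back to Carri\`ere and Ghys~\cite{CG}.

\begin{prop}\label{p:b1}
Some finite covering of $X$ has positive first Betti number.
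\end{prop}
\begin{proof}
We first show that near each $x\in\widetilde X$ one can write $F=\nu\circ u$, with $u$ a holomorphic function and $\nu$ an injective holomorphic map from a disc to $V$. Write a non-constant component of $F-F(x)$ as a power of a germ $u$ which is not itself a proper power. The factorization theorem of Mattei and Moussu~\cite{MM} says that every holomorphic germ $v$ with $dv\wedge du=0$ is a convergent power series in $u$. By Lemma~\ref{l:rank} this applies to all the $F_k$. Choose a disc through $x$, with a coordinate $t$ in which $u=t^m$. On this disc $F$ has the form $\nu(t^m)$ with $\nu$ holomorphic. Then $F=\nu\circ u$ holds for the germs of all components, and so on a fixed connected neighbourhood of $x$.

To make $\nu$ injective, choose the coordinate $s$ on its domain so that one component of $\nu-\nu(0)$ is a power of $s$. Replacing $u$ by a power, we may assume that the exponents in the Taylor series of $\nu$ have no common factor. Now $\nu(s)=\nu(s')$ implies $s'=\lambda s$ for one of finitely many roots of unity $\lambda$. For $\lambda\ne1$ the map $\nu(\lambda s)-\nu(s)$ has an isolated zero at the origin. So $\nu$ is injective on a smaller disc.

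Such factorizations are unique in the following sense. Suppose that $\nu\circ u=\nu'\circ u'$ near a point of some complex manifold, with $\nu,\nu'$ injective and $u,u'$ non-constant. Then $u$ and $u'$ are open maps with the same fibers, so $u'=\phi\circ u$ for a homeomorphism $\phi$. Restricting to a disc on which $u$ is non-constant shows that $\phi$ is holomorphic. So the germs of $\nu$ and $\nu'$ differ by a reparametrization.

Consider the set of all germs of injective holomorphic maps from pointed discs to $V$, up to reparametrization. Every injective holomorphic disc in $V$ defines a chart for this set, and the transition maps are holomorphic. The resulting space is Hausdorff. Indeed, if the germs of $\nu$ and $\nu'$ at $0$ are distinct and cannot be separated, then the origin is a non-isolated point of the analytic set $\{(s,s'):\nu(s)=\nu'(s')\}$. This set then contains a curve through the origin, and uniqueness, applied to a parametrization of the curve, shows that the two germs agree.

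The local factorizations of $F$ define an equivariant holomorphic map from $\widetilde X$ to one component of this space. Let $\Sigma$ be the universal covering of that component. Lifting, we obtain a homomorphism $\rho\colon G\to\Aut(\Sigma)$ and a factorization
$$
F\colon\widetilde X\stackrel{\Phi}{\longrightarrow}\Sigma\stackrel{N}{\longrightarrow}V
$$
into non-constant equivariant holomorphic maps. As $N$ is non-constant, $\Sigma$ is the plane or the disc. The group $\rho(G)$ is infinite, since otherwise $\Phi$ would descend to a non-constant holomorphic function on a finite covering of $X$.

An infinite finitely generated group that is solvable or Fuchsian has a subgroup of finite index with positive first Betti number. The group $\Aut(\C)$ is solvable, and a subgroup of $\PSL_2(\R)$ is solvable, discrete or dense. So it remains to exclude the case that $\Sigma$ is the disc and $\rho(G)$ is dense.

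In that case $\rho(G)$ contains a dense free subgroup~\cite{CG,BG}. Choosing two non-commuting elements of it, we find $a,b\in G$ that freely generate a free group, with $\rho(a)$ and $\rho(b)$ as close to the identity as we like. Fix $s,s'\in\Sigma$ with $v=N(s)-N(s')\neq0$. The linear action on $V$ satisfies $gv=N(\rho(g)s)-N(\rho(g)s')$. So $(a+a^{-1}+b+b^{-1})v$ can be made arbitrarily close to $4v$. But by Kesten's theorem~\cite{Ke} this operator has norm $2\sqrt3$ on $\ell^2(G)$, and hence on $V$. This is a contradiction.
\end{proof}

\subsection{Normal subgroups}\label{ss:normal}

We need a substitute for the theorem of Hempel and Jaco~\cite{HJ} on finitely generated normal subgroups of three-manifold groups. We obtain it from the non-planarity of the graph $K_{3,3}$, by the method of Bestvina, Kapovich and Kleiner~\cite{BKK}. Their result on extensions concerns embeddings in manifolds, and assumes a weakly convex kernel and a Lipschitz section, so we give a direct proof.

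\begin{prop}\label{p:normal}
Let $1\to K\to G\to\Gamma\to1$ be an exact sequence of finitely generated groups. If $G$ coarsely embeds in a duality space, then $K$ or $\Gamma$ is virtually cyclic (possibly finite).
\end{prop}
\begin{proof}
Suppose that neither is virtually cyclic. All chains in this proof have coefficients in $\Z/2$.

\smallskip\noindent
\emph{Step 1: rays.}
A \emph{ray} in a group is a sequence $(x_m)_{m\ge0}$ with $x_0=1$ and with $d(x_m,x_{m+1})$ bounded. Two rays \emph{diverge} if for every $R$ there are only finitely many pairs $(m,m')$ with $d(x_m,x'_{m'})\le R$. In particular each of them then leaves every finite set.

A finitely generated group that is not virtually cyclic contains three pairwise diverging rays. If it is virtually nilpotent, then it contains $\Z^2$, and we take three half-axes. Otherwise, by the theorems of Gromov and Varopoulos, the transition probabilities of simple random walk after $l$ steps are uniformly $O(l^{-5/2})$, see~\cite[Chapter~VI]{VSC}. For two independent walks, the expected number of pairs $(m,m')$ as above is then at most a constant, depending on $R$, times $\sum_{l\ge1}l^{-3/2}$. So three independent walks almost surely diverge pairwise.

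Choose three such rays $(k^i_m)$ in $K$, and lift three such rays in $\Gamma$ to rays $(t^j_n)$ in $G$, where $i,j\in\{1,2,3\}$.

\smallskip\noindent
\emph{Step 2: quadrants.}
Define chains on $G$ by
$$
c_{00}=(1),\qquad c_{i0}=\sum_m(k^i_m,k^i_{m+1}),\qquad c_{0j}=\sum_n(t^j_n,t^j_{n+1}) ,
$$
so that $\partial c_{i0}=\partial c_{0j}=c_{00}$. We construct $2$-chains $c_{ij}$ with $\partial c_{ij}=c_{i0}+c_{0j}$, omitting the superscripts.

Let $\mathcal S$ be a finite symmetric generating set of $K$ containing all the $k_m^{-1}k_{m+1}$. For each $s\in\mathcal S$ and each of the finitely many elements $t=t_n^{-1}t_{n+1}$, fix a word in $\mathcal S$ representing $t^{-1}st$. Define paths $\lambda_{m,n}$ from $k_mt_n$ to $k_{m+1}t_n$ as follows. The path $\lambda_{m,0}$ is a single edge. To obtain $\lambda_{m,n+1}$, replace each edge $(g,gs)$ of $\lambda_{m,n}$ by the path from $gt$ to $gst$ spelled by the chosen word, where $t=t_n^{-1}t_{n+1}$. The edge, its replacement, $(g,gt)$ and $(gs,gst)$ form a cycle of uniformly bounded diameter, which we cone off from $g$. The sum $q_{m,n}$ of these cones over the edges of $\lambda_{m,n}$ has boundary
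$$
\lambda_{m,n}+\lambda_{m,n+1}+(k_mt_n,k_mt_{n+1})+(k_{m+1}t_n,k_{m+1}t_{n+1}) .
$$
Its vertices lie in $k_mL_n$, where $L_n\subset Kt_n\cup Kt_{n+1}$ is a finite set independent of $m$. A given point of $G$ lies in only finitely many of the sets $k_mL_n$, since its image in $\Gamma$ bounds $n$, and then $m$ is bounded as well. So $c_{ij}=\sum_{m,n}q_{m,n}$ is a chain, and it has the required boundary.

For $\sigma=(i,j)\in\{0,1,2,3\}^2$, let $|\sigma|$ be the number of non-zero entries, which is the dimension of $c_\sigma$. Call $(i,j)$ and $(i',j')$ \emph{disjoint} if neither $i=i'\ne0$ nor $j=j'\ne0$. If $\sigma$ and $\tau$ are disjoint, then for every $R$ there are only finitely many pairs of vertices of $c_\sigma$ and $c_\tau$ at distance at most $R$. Indeed, divergence in $\Gamma$ bounds the indices $n$ and $n'$ of such a pair, and divergence in $K$ then bounds $m$ and $m'$. (The index belonging to a zero entry is taken to be zero.)

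\smallskip\noindent
\emph{Step 3: the obstruction.}
The $c_\sigma$ form the basis of a finite chain complex. Let $D$ be the subcomplex of its tensor square spanned by the $c_\sigma\otimes c_\tau$ with $\sigma,\tau$ disjoint, and let $\iota$ be the involution exchanging the factors. Separating the first entries from the second ones gives $D\cong D'\otimes D'$, where $D'$ is the augmented chain complex of a hexagon, placed in degrees $0,1,2$. So $D$ has homology only in degree $4$. Hence we can successively choose $w_k\in D_k$ with
$$
\partial w_1=c_{00}\otimes c_{00},\qquad\partial w_{k+1}=(1+\iota)w_k\quad(k=1,2,3),
$$
each right-hand side being a cycle.

Steenrod's products $\cup_l$~\cite{St} are given by sums of products of values on faces, and satisfy
$$
\delta(x\cup_l y)=\delta x\cup_l y+x\cup_l\delta y+x\cup_{l-1}y+y\cup_{l-1}x
$$
modulo $2$, with $\cup_{-1}=0$. Moreover, $x\cup_3x=x$ for a $3$-cochain $x$. Let $f$ be the coarse embedding, and write $Q_\sigma=Qf_*c_\sigma$. By Step 2 and (D2), all the products $Q_\sigma\cup_lQ_\tau$ with $\sigma,\tau$ disjoint are coarse. So we can define a linear map $I\colon D\to\Z/2$ by
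$$
I(c_\sigma\otimes c_\tau)=\langle Q_\sigma\cup_{3-|\sigma|-|\tau|}Q_\tau,\mu\rangle .
$$
It vanishes on $D_4$, and $I(c_{00}\otimes c_{00})=1$ by (D3). The coboundary of $Q_\sigma\cup_{4-|\sigma|-|\tau|}Q_\tau$ evaluates to zero on $\mu$, which by (D1) says that $I\circ\partial=I\circ(1+\iota)$. We arrive at the contradiction
\[
1=I(\partial w_1)=I(\partial w_2)=I(\partial w_3)=I(\partial w_4)=I((1+\iota)w_4)=0 . \qedhere
\]
\end{proof}

\subsection{The main argument}

By~\ref{ss:free} and Lemma~\ref{l:examples}, the following statement implies Theorem~\ref{t:main1}.

\begin{thm}\label{t:main2}
An infinite K\"ahler group that coarsely embeds in a duality space has a subgroup of finite index which is the fundamental group of a closed orientable surface.
\end{thm}
\begin{proof}
Let $G=\pi_1(X)$ be such a group. The hypotheses pass to subgroups of finite index, so by Proposition~\ref{p:b1} we may assume that $b_1(X)>0$. Lemma~\ref{l:rank}, applied to this new $X$, shows that its Albanese image is a curve. This curve is then smooth of positive genus, and the Albanese map has connected fibers. By a lemma of Catanese~\cite{Cat}, quoted as~\cite[Lemma~3]{Ko}, such a fibration induces a surjection with finitely generated kernel from $G$ to an orbifold fundamental group of the base. Passing to a further finite covering, we obtain an exact sequence
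$$
1\longrightarrow K\longrightarrow G\longrightarrow\pi_1(S)\longrightarrow1 ,
$$
with $K$ finitely generated and $S$ a closed orientable surface of positive genus. By Proposition~\ref{p:normal}, $K$ is virtually cyclic. So it has a characteristic subgroup $K_0$ of finite index which is trivial or infinite cyclic.

The centralizer of $K/K_0$ in $G/K_0$ has finite index, and is a central extension of a surface group by a finite abelian group. This extension splits over any finite covering of the surface whose degree is divisible by the order of that abelian group. Passing to finite index again, we may therefore assume that $K=K_0$, and also that $K$ is central.

If $K\cong\Z$, then $G$ is the fundamental group of an oriented circle bundle over $S$, and we conclude as in~\cite{Ko}. For zero Euler number $b_1(G)$ is odd, and for non-zero Euler number the cup product vanishes on $H^1(G;\R)\neq0$. Neither is possible for a K\"ahler group. Hence $K$ is trivial.
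\end{proof}

\subsection{The role of torsion}\label{ss:torsion}

A torsion-free group with a closed orientable surface group as a subgroup of finite index is a closed surface group. If it is K\"ahler, then the surface is orientable by the Hard Lefschetz theorem; see~\cite[2.4]{Ko}. So for torsion-free groups no passage to finite index is needed in Theorem~\ref{t:main1}. This applies in particular to the infinite K\"ahler fundamental groups of orientable three-manifolds, which are torsion-free by the sphere theorem because they have one end.

\begin{proof}[Proof of Corollary~\ref{c:PD}]
The first assertion follows because $PD_3$-groups are torsion-free. For the second, a K\"ahler group $G$ quasi-isometric to a $PD_3$-group would be virtually a surface group, so that $H^2(G;\Z G)\ne0$. But this is the cohomology of the complex of coarse cochains, which is a quasi-isometry invariant and vanishes in degree two for $PD_3$-groups.
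\end{proof}

In the presence of torsion, finite index is needed even for three-manifold groups themselves. Remove from $T^2\times\R$ the four fixed points of the involution $(x,t)\mapsto(-x,-t)$. The quotient is a non-orientable three-manifold with fundamental group $\Z^2\rtimes_{-1}\Z/2$. This group is K\"ahler: divide the product of an elliptic curve and a K3 surface by the involution that acts as $-1$ on the first factor and as an Enriques involution on the second. The three-manifold in this example contains two-sided projective planes, so the reduction to the aspherical case in~\cite[2.3]{Ko} does not apply to it. For such manifolds the conclusion of~\cite[Theorem~1]{Ko} has to be understood up to finite index, as in Theorem~\ref{t:main1}.

\end{document}
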